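# Eigen-convergence of Gaussian kernelized graph Laplacians at any average degree above one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Take $N$ random samples on a closed $d$-dimensional manifold. Join each pair independently with probability proportional to a Gaussian kernel of bandwidth $\epsilon$, normalized so that the average degree is a constant $c$. We prove that for every $c>1$ the Laplacian of the giant component converges spectrally to the Laplace–Beltrami operator after division by $\epsilon(\bar D-2)$, where $\bar D$ is the mean degree of that component. For $c\le1$ there is no giant component. Up to logarithms, the relative error of the $k$-th eigenvalue is at most $\epsilon k^{2/d}+(N\epsilon^{d/2})^{-1}+\sqrt{k/N}$, uniformly in $k$. For fixed $k$ and $d\ge2$ this gives the rate $N^{-2/(d+2)}$. Thus a graph with little more than $N/2$ edges converges faster than the rate $N^{-2/(d+4)}$ previously proved for the full kernel matrix. Eigenvectors converge as well. The same law holds without smoothness, for spread-out kernels on spaces of polynomial growth and for deterministic point sets.

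## 1 Introduction

Laplacian eigenmaps [4] and diffusion maps [10] describe a data set through the low-lying eigenpairs of a graph Laplacian. For data on a manifold $\mathcal M$, their justification is that these eigenpairs approach those of the Laplace–Beltrami operator. Cheng and Wu [9] proved this for the Gaussian kernel

$$K_\epsilon(x,y)=(4\pi\epsilon)^{-d/2}e^{-\|x-y\|^2/4\epsilon},$$

with eigenvalue rate $N^{-2/(d+4)}$ up to logarithms. Their condition on $\epsilon$ gives each point at least order $\epsilon^{-2}\log N$ effective neighbours. They named the extension to very sparse graphs as an important open direction.

We determine how many edges are needed when the edges are drawn at random from the kernel. Let $x_1,\dots,x_N$ be uniform samples, and join $i$ and $j$ independently with probability $\frac cN\mathrm{Vol}(\mathcal M)K_\epsilon(x_i,x_j)$. This unweighted graph has about $cN/2$ edges. Let $W$ and $D$ be the adjacency and degree matrices of its largest component, let $\bar D$ be the mean degree of that component, and put

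$$L_{un}=\frac{D-W}{\bar D-2},\qquad L_{rw}=\frac{I-D^{-1}W}{1-2/\bar D}.\tag{1.1}$$

Write $\mu_k$ for the Laplace–Beltrami eigenvalues and $\kappa$ for a sufficiently large power of $\log N$. Theorem 7.1 states the following. If $c>1$ and $\epsilon+(N\epsilon^{d/2})^{-1}\le1/\kappa$, then with probability at least $1-N^{-10}$ the eigenvalues $\lambda_k$ of either matrix satisfy

$$\Big|\frac{\lambda_k}{\epsilon\mu_k}-1\Big|\le\kappa\Big(\epsilon\mu_k+\frac1{N\epsilon^{d/2}}+\sqrt{\frac kN}\Big)\quad\text{for all $k\ge2$ with }\epsilon\mu_k\le1/\kappa.\tag{1.2}$$

The result has four main features.

- **The threshold is sharp and the constant is explicit.** For $c\le1$ all components have $o(N)$ vertices. For $c>1$ the whole leading effect of sparsity is to replace $\bar D$ by $\bar D-2$, a number that is read from the graph.
- **The rate improves on that known for the full kernel.** With $\epsilon=N^{-2/(d+2)}$, a fixed eigenvalue has error $N^{-2/(d+2)}+N^{-1/2}$, up to logarithms.
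- **Many eigenvalues converge at once.** With $N\epsilon^{d/2}$ polylogarithmic, (1.2) recovers $N/\mathrm{polylog}\,N$ eigenvalues with vanishing relative error, and no eigen-gap is assumed.
- **Smoothness is not needed for the law itself.** We deduce (1.2) from Theorem 6.1, which compares the sparse graph with the kernel operator on a general space.

Table 1 lists the results. The sections follow the steps of the proof, with the Gaussian kernel and density correction treated in Section 7.

**Table 1.** Summary of results, up to powers of $\log N$.

| Result | Setting | Bound |
|---|---|---|
| Poincaré inequality on the giant component, Prop. 4.1 | general | constant $\mathrm{polylog}\,N$ |
| Corrected Dirichlet form, Prop. 5.1 | general | $\eta$, see (2.1) |
| Eigenvalues and eigenvectors, Thm. 6.1 | general | $\eta$, and $\sqrt\eta$ under a relative gap |
| Fixed eigenvalue, Thm. 7.1 | manifold, $d\ge2$, $\epsilon=N^{-2/(d+2)}$ | $N^{-2/(d+2)}$ |
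| Fixed eigenvector, Thm. 7.1 | manifold, $d\ge2$, $\epsilon\ge N^{-2/(d+2)}$ | $\sqrt\epsilon$, from above and below |

**Notations.** The letters $C$ and $c_0$ denote large and small positive constants. They depend only on the fixed parameters $A,d,c$ introduced below and may change from line to line. We write $X\lesssim Y$ if $X\le(\log N)^bY$ for some $b=b(d)$ and all $N\ge N_0(A,d,c)$. We write $X=\tilde O(Y)$ if $|X|\lesssim Y$. Balls are closed, and $\operatorname{osc}$ is supremum minus infimum.

### 1.1 Overview of main results

#### 1.1.1 Set-up and assumptions

Let $(\mathcal M,\mathrm{dist})$ be a compact metric space with a Borel probability measure $\pi$. Fix $A,d\ge1$ and $c>1$. Everything else may depend on $N$, including a length $r>0$, a volume $v\in(0,1]$ and a tolerance $\delta\ge0$.

**Assumption 1 (Geometry at scale $r$).**

(A1) For all $x$ and all $s\ge1$, $\pi(B(x,r/2))\ge v/A$ and $\pi(B(x,sr))\le As^dv$.

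(A2) Any $x,y$ are joined by a chain of at most $A(1+\mathrm{dist}(x,y)/r)$ steps, each of length at most $r$.

**Assumption 2 (Kernels and data).**

(B1) $K$ and $H$ are symmetric Borel kernels. Both lie between $(Av)^{-1}\mathbf 1_{\{\mathrm{dist}(x,y)\le5r\}}$ and $Av^{-1}e^{-\mathrm{dist}(x,y)/(Ar)}$.

(B2) For every $x$, $\int H(x,y)\pi(dy)=1$ and $\int|K-H|(x,y)\pi(dy)\le\delta$.

(B3) The points $x_1,\dots,x_N$ are independent. The average $\tilde\pi$ of their laws satisfies $|d\tilde\pi/d\pi-1|\le\delta$.

The graph $G$ joins $i\ne j$ with probability $cK(x_i,x_j)/N$, independently given the points. We put $m=Nv$, which is the order of the number of candidate neighbours of a point. Throughout,

$$\delta+1/m\le(\log N)^{-b_0},\tag{1.3}$$

where $b_0=b_0(d)\ge12$ is sufficiently large. No exponent hidden in $\lesssim$ depends on $b_0$.

Assumption 1 holds at all small scales on every compact geodesic Ahlfors-regular space, for instance a manifold with boundary or the Sierpiński carpet. The points may also be deterministic, with $\mathcal M=\{x_1,\dots,x_N\}$ and $\pi$ uniform. Then $G$ is a random sparsification of a given kernel matrix. Spread-out bond percolation on a discrete torus is an example.

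#### 1.1.2 The factor $\bar D-2$

Near a typical vertex, $G$ looks like a Poisson branching tree whose edges carry independent steps of the kernel $H$. A walk that crosses an edge and returns undoes that step. Its displacement therefore depends only on the length of its path after backtracks are erased.

At a vertex of degree $D_i$, one move shortens this reduced path and $D_i-1$ moves lengthen it. The net gain is $D_i-2$, and averaging gives (1.1).

In particular, the graph Dirichlet form of a sampled eigenfunction has the wrong limit, with $\bar D$ in place of $\bar D-2$. We obtain correct candidate eigenvectors by running the heat flow of the sparse graph itself for a polylogarithmic time. A walk of that length inspects only polylogarithmically many vertices. It can therefore be coupled to a walk on the tree with failure probability $\tilde O(\delta+1/m)$. This is why the bias in (1.2) is $1/m$ rather than $1/\sqrt m$.

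#### 1.1.3 Road-map of analysis

- Step 0. Forms defined by short walks are close, in operator norm, to their values on the tree.
- Step 1. A Poincaré inequality on the giant component shows that vectors of small energy are close to sampled low-frequency functions.
- Step 2. We compute the energy, mass and residual of the heat-corrected candidates.
- Step 3. The candidates are weakly coupled to their orthogonal complement, so they determine the low spectrum.

### 1.2 More related works

The variational approach to eigen-convergence goes back to [6], and [13, 7, 9] developed it for random samples. The best eigenvalue rate we know of for kernel graph Laplacians in general dimension is $N^{-2/(d+4)}$ [9, 14, 11]. First-order expansions are given in [3]. Divol [11] proves a relative error of order $m^{-1/2}$ on general metric measure spaces. In all of these works the degree tends to infinity. The minimax lower bound in [14] concerns unknown densities of limited smoothness and does not conflict with (1.2). Faster estimators that are not graph Laplacians, on a known manifold, are studied in [8].

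The closest work at bounded degree is by Armstrong and Venkatraman [2]. They prove spectral convergence with rates for the fixed-radius graph on a supercritical Poisson cloud in a Euclidean domain. There the effective diffusivity is defined by a homogenization problem and has no closed form. Graph distances on the giant component of a fixed-radius graph on a manifold are studied in [12]. The paper [16] reconstructs a metric from a random graph with fixed connection profile and degree about $\sqrt N$.

Several ingredients have earlier sources.

- The threshold $c=1$ in the spread-out limit is due to Penrose [20]; see also [5].
- The expression $1-2/\bar D$ is the known speed of random walk on unimodular trees [18, 1]. The same expression occurs in effective medium theory [17].
- Approximating a corrector by a semigroup is standard in homogenization, see for example [15].
- Step 1 combines two-round exposure with the sampling argument of Spielman and Srivastava [21]. Their sparsifiers use order $N\log N$ edges.
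- The comparison of the Gaussian kernel with the manifold heat kernel is taken from [9].

## 2 Preliminaries

### 2.1 The population operator and cells

Let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\pi)$. Put

$$\mathcal E(f,g)=\langle f,(I-H)g\rangle,\qquad \mathcal E(f)=\mathcal E(f,f),\qquad |f|_{\mathcal E}=\mathcal E(f)^{1/2}.$$

The operator $H$ is Hilbert–Schmidt. Let $0=\nu_1\le\nu_2\le\cdots$ be the eigenvalues of $I-H$ below $1$, with orthonormal eigenfunctions $\varphi_k$. The eigenvalue equation defines each $\varphi_k$ at every point.

For $\Lambda\le1/2$ let $\mathcal V_\Lambda=\mathrm{span}\{\varphi_k:\nu_k\le\Lambda\}$, and let $\mathcal V=\mathcal V_{1/2}$. Then $\dim\mathcal V\le4\|H\|_{HS}^2\le4A/v\le N$.

Let $\mathcal N(\Lambda)\ge1$ be the least number such that every $f\in\mathcal V_\Lambda$ satisfies

$$\sup f^2\le\mathcal N(\Lambda)\|f\|^2,\qquad \sup_{\mathrm{dist}(x,y)\le r}(f(x)-f(y))^2\le\mathcal N(\Lambda)\mathcal E(f).$$

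Our error parameter is

$$\eta(\Lambda)=\Lambda+\delta+\frac1m+\sqrt{\frac{\mathcal N(\Lambda)}N}.\tag{2.1}$$

Choose a maximal family of points $z_\alpha$ with mutual distances greater than $r$, and let $Q_\alpha$ be the Voronoi cells. Write $\alpha\sim\beta$ if $0<\mathrm{dist}(z_\alpha,z_\beta)\le3r$, and let $\alpha(i)$ index the cell containing $x_i$. Assumption 1 gives three facts.

- We have $v/A\le\pi(Q_\alpha)\le Av$, so there are at most $A/v\le N$ cells.
- For $s\ge1$, a ball of radius $sr$ meets at most $Cs^d$ cells.
- The cells of two points at distance at most $sr$ are joined by a simple path of at most $Cs$ adjacent cells.

For $f\in L^2(\pi)$ with cell averages $\bar f_\alpha$, put

$$e_\alpha(f)=\int_{Q_\alpha}(f-\bar f_\alpha)^2d\pi+v\sum_{\beta\sim\alpha}(\bar f_\alpha-\bar f_\beta)^2.$$

**Lemma 2.1.** *For all $f\in L^2(\pi)$, $c_0\mathcal E(f)\le\sum_\alpha e_\alpha(f)\le C\mathcal E(f)$. For $f\in\mathcal V$ and $s\ge1$,*

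$$v\sum_\alpha\sup_{B(z_\alpha,sr)}f^2\le Cs^d\|f\|^2,\qquad v\sum_\alpha\Big(\operatorname*{osc}_{B(z_\alpha,sr)}f\Big)^2\le Cs^{d+1}\mathcal E(f).$$

*In particular $\nu_2>0$ and $\mathcal N(\Lambda)\le C/v$.*

The proof is in Appendix A.

### 2.2 The graph, the walk and the tree

Fix

$$\ell=\lceil\log^2N\rceil,\qquad\Gamma=\lceil\log^3N\rceil,\qquad h=r\log^4N.$$

Let $\Omega_0$ be the event that all degrees are at most $\Gamma$, all edges have length at most $h$, and every cell contains at most $12Am$ points. Chernoff bounds and (B1) give

$$\Pr(\Omega_0^c)\le e^{-\frac12\log^3N}.\tag{2.2}$$

Let $U$ be the set of vertices whose component has at least $\ell$ vertices. From now on $D$, $W$ and $L=D-W$ refer to the graph induced on $U$. For vectors in $\mathbb R^U$ define

$$(u,u')_w=\frac1N\sum_{i\in U}w_iu_iu_i',\qquad E_N(u,u')=\frac1N\sum_{\text{edges }ij}(u_i-u_j)(u_i'-u_j').$$

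The weight is $w_i=1$ for $L_{un}$ and $w_i=\min(D_i,\Gamma)$ for $L_{rw}$. We call these cases $w=1$ and $w=D$. The subscript $N$ denotes the case $w=1$, so that $E_N(u,u')=(u,Lu')_N$. We write $E_N(u)=E_N(u,u)$ and $\rho f=(f(x_i))_{i\in U}$.

We use the following walk $X_t$ on any graph. From a vertex of degree at most $\Gamma$, it moves to each neighbour with probability $1/(2\Gamma)$ and otherwise stays. At a vertex of larger degree it stays. On $\Omega_0$ its transition matrix on $U$ is

$$P=I-\frac{L}{2\Gamma},$$

which is symmetric and satisfies $0\le P\le I$. Write $\mathsf E_o$ for expectation over the walk started at $o$. Let $\xi_t$ be the length of its path after idle steps and, repeatedly, backtracks have been erased.

Let $\mathcal T$ be the Galton–Watson tree with Poisson$(c)$ offspring and root $o$. Give the root a position with law $\pi$. Give each child of a vertex at $x$ an independent position with law $H(x,\cdot)\pi$. On $\mathcal T$, $\xi_t$ is the distance from $o$ to $X_t$.

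The survival probability $\theta>0$ solves $1-\theta=e^{-c\theta}$. Put

$$\theta_1=\theta,\qquad\theta_D=\mathbb E[D_o;|\mathcal T|=\infty]=c\theta(2-\theta),\qquad\sigma=\theta_D-2\theta_1.$$

We have $\sigma>0$, because $-\log(1-\theta)>2\theta/(2-\theta)$. Let $\chi=\mathbf 1_{\{|\mathcal T|\ge\ell\}}$. Since $\Pr(|\mathcal T|=n)\le(ce^{1-c})^n$,

$$\mathbb E[\chi w_o]=\theta_w+O(1/N).\tag{2.3}$$

### 2.3 Two matrix inequalities

*Matrix Chernoff* [22, Theorem 1.1]. Let $Y_j$ be independent positive semidefinite $n\times n$ matrices with $\|Y_j\|\le\varrho$ and $\sum\mathbb EY_j=I$. Then $\Pr(\lambda_{\min}(\sum Y_j)\le\frac12)\le ne^{-1/(8\varrho)}$.

*Matrix Efron–Stein* [19, Theorem 4.2]. Let $Y$ be a bounded symmetric matrix function of independent variables $\Xi=(\Xi_j)$. Let $Y^{(j)}$ be its value when $\Xi_j$ is resampled, and put $V=\frac12\sum_j\mathbb E[(Y-Y^{(j)})^2\mid\Xi]$. For every integer $q\ge1$,

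$$\big(\mathbb E\operatorname{tr}(Y-\mathbb EY)^{2q}\big)^{1/2q}\le\sqrt{2(2q-1)}\,\big(\mathbb E\operatorname{tr}V^q\big)^{1/2q}.$$

A non-symmetric $Y$ is handled by applying this to $\begin{pmatrix}0&Y\\Y^T&0\end{pmatrix}$.

## 3 Tree approximation of walk forms in Step 0

Write $f(X_t)$ for the value of $f$ at the position of $X_t$. Define

$$Z_t^w(f,g)=\frac1N\sum_{o\in U}w_of(x_o)\,\mathsf E_og(X_t),$$

$$F_t(f,g)=\frac1{2N}\sum_{o\in U}\mathsf E_o\big[(f(X_t)-f(x_o))(g(X_t)-g(x_o))\big].$$

On $\Omega_0$ these equal $(\rho f,P^t\rho g)_w$ and $(\rho f,(I-P^t)\rho g)_N$.

Given the shape of $\mathcal T$ and the walk, the positions along the path from $o$ to $X_t$ form a stationary $H$-chain. The corresponding quantities on the tree are therefore

$$\bar Z_t^w(f,g)=\mathbb E\big[\chi w_o\langle f,H^{\xi_t}g\rangle\big],\qquad\bar F_t(f,g)=\mathbb E\big[\chi\langle f,(I-H^{\xi_t})g\rangle\big].\tag{3.1}$$

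The results of this section hold for every fixed $c>0$.

**Proposition 3.1 (Tree approximation).** *Let $0\le t\lesssim1$ and $R=(t+\ell+1)h$. Take one of the following two cases:*

- *$\Phi=Z_t^w$ and $M_\alpha f=\sup_{B(z_\alpha,R)}|f|$;*
- *$\Phi=F_t$ and $M_\alpha f=\operatorname{osc}_{B(z_\alpha,R)}f$.*

*Let $\mathcal W$ be a deterministic space of Borel functions, of dimension at most $N$, with a Euclidean norm $|\cdot|$. Suppose that, for some $\mathcal N\ge1$ and all $f\in\mathcal W$,*

$$\max_\alpha(M_\alpha f)^2\lesssim\mathcal N|f|^2,\qquad v\sum_\alpha(M_\alpha f)^2\lesssim|f|^2.\tag{3.2}$$

*Then, with probability at least $1-N^{-20}$, for all $f,g\in\mathcal W$,*

$$|\Phi(f,g)-\bar\Phi(f,g)|\lesssim\Big(\delta+\frac1m+\sqrt{\frac{\mathcal N}N}\Big)|f||g|.$$

The proof needs a coupling. An *exploration* starts with the root discovered. At each step it chooses a discovered, unexplored vertex and reveals all its neighbours and their positions. The choice may use what has been revealed and independent randomness.

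**Lemma 3.2.** *Choose the root $o$ uniformly from $\{1,\dots,N\}$ and condition on $(o,x_o)$. An exploration of $G$ with at most $n$ steps can be coupled with the same exploration of $\mathcal T$ started at $x_o$. Except with probability $C(n^2\Gamma/m+n\delta)$, they reveal the same tree with the same positions.*

*Proof.* We may assume that $n/m$ is small. We also declare failure if a degree above $\Gamma$ is revealed. Suppose no failure has occurred, so at most $1+n\Gamma$ vertices are discovered, and explore a vertex at $x$.

Its possible edges to other discovered, unexplored vertices have not been tested. One of them is present with probability at most $Cn\Gamma/m$.

The undiscovered vertices are conditionally independent. The law of each position has been reweighted by $\prod_e(1-cK(x_e,\cdot)/N)$, over the explored vertices $e$, and then normalized. This changes its density by a factor $1+O(n/m)$. Each undiscovered vertex becomes a neighbour with probability at most $C/m$.

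It follows that the intensity measure of the new neighbours differs from $cK(x,\cdot)\tilde\pi$ by $O(n\Gamma/m)$ in total variation. By (B2) and (B3), the latter measure differs from $cH(x,\cdot)\pi$ by $O(\delta)$.

By Le Cam's inequality, the distance between the process of new neighbours and a Poisson process of the same intensity is at most the sum of the squared success probabilities. This sum is $O(1/m)$. Two Poisson processes are no further apart in total variation than their intensities. Finally, $\Pr(\mathrm{Poisson}(c)\ge\Gamma)\le1/m$. Summing over the $n$ steps proves the lemma. ∎

**Remark 1 (No giant component for $c\le1$).** Membership of $o$ in $U$ is decided in $\ell$ steps. Thus $\mathbb E|U|/N\le\Pr(|\mathcal T|\ge\ell)+o(1)$. This tends to zero when $c\le1$, so the largest component then has $o(N)$ vertices in probability.

*Proof of Proposition 3.1.* By (3.2), $M_\alpha f\le N|f|$. In the second case, chaining through the cells gives $\operatorname{osc}_{\mathcal M}f\le N^2|f|$. In both cases the quantity under the sum and the expectation in $\Phi$ is always at most $N^4|f||g|$.

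*The mean.* The mean $\mathbb E\Phi(f,g)$ is the expectation of that quantity, times $\mathbf 1_{\{o\in U\}}$, for a uniform root. The position of the root has law $\tilde\pi$. An exploration with $t+1+\ell$ steps determines the quantity.

If $x_o\in Q_\alpha$ and the walk uses only edges of length at most $h$, the quantity is at most $\Gamma M_\alpha f\,M_\alpha g$. The walk uses a longer edge with probability at most $e^{-\frac12\log^3N}$, both in $G$ and in $\mathcal T$. Apply Lemma 3.2 and then replace $\tilde\pi$ by $\pi$. This gives

$$|\mathbb E\Phi(f,g)-\bar\Phi(f,g)|\lesssim\Big(\delta+\frac1m\Big)v\sum_\alpha M_\alpha f\,M_\alpha g+\frac{|f||g|}N\lesssim\Big(\delta+\frac1m\Big)|f||g|.$$

*The fluctuation.* Build $G$ from independent uniform variables $\upsilon_{ij}$, joining $i<j$ when $\upsilon_{ij}\le cK(x_i,x_j)/N$. Let $\Xi_j=(x_j,(\upsilon_{ij})_{i<j})$. Resampling $\Xi_j$ moves $x_j$ to a point $x_j'$ and changes only edges at $j$. Suppose first that both configurations satisfy $\Omega_0$.

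Let $S_0$ consist of $j$ and its neighbours in either graph. Let $S$ be the union of $S_0$ and all components, in either graph, that meet $S_0$ and have fewer than $\ell$ vertices. Then $|S|\le C\Gamma\ell$.

A trajectory that avoids $S$ has the same probability and the same contribution in both graphs. The transition matrices are doubly stochastic. Hence the trajectories that meet $S$, summed over all starting points, have total probability at most $(t+1)|S|$ in each graph. Each of them stays within $(t+\ell)h$ of $x_j$ or of $x_j'$. If these two points lie in $Q_\alpha$ and $Q_{\alpha'}$, we obtain

$$|\Phi(f,g)-\Phi^{(j)}(f,g)|\lesssim N^{-1}(M_\alpha f\,M_\alpha g+M_{\alpha'}f\,M_{\alpha'}g).$$

Let $Y_j$ be the matrix of this difference in an orthonormal basis of $\mathcal W$. The first bound in (3.2) gives

$$|Y_jf|^2+|Y_j^Tf|^2\lesssim\mathcal NN^{-2}\big((M_\alpha f)^2+(M_{\alpha'}f)^2\big).$$

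Each cell contains at most $Cm$ points, and $\sum_j\Pr(x_j'\in Q_\alpha)\le Cm$. By the second bound in (3.2), these configurations contribute a matrix of norm $\lesssim\mathcal N/N$ to $V$.

The other configurations contribute a matrix of norm at most

$$4N^8\sum_j\Pr(\text{one of the two configurations violates }\Omega_0\mid\Xi).$$

Take $q=\lceil\log N\rceil$. By Jensen's inequality and (2.2), the $q$-th moment of this expression is at most $2(4N^9)^qe^{-\frac12\log^3N}\le N^{-q}$.

The matrix Efron–Stein inequality now gives $(\mathbb E\|\Phi-\mathbb E\Phi\|^{2q})^{1/2q}\lesssim\sqrt{\mathcal N/N}$ in operator norm. Markov's inequality finishes the proof. ∎

## 4 Poincaré inequality on the giant component in Step 1

We return to $c>1$.

**Proposition 4.1 (Poincaré inequality).** *There is $\kappa_0=(\log N)^{b(d)}$ such that, with probability at least $1-N^{-15}$, the event $\Omega_0$ and the following statements hold.*

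1. *The set $U$ is a single connected component.*
2. *The matrix $L$ has at most $A/v$ eigenvalues below $1/\kappa_0$.*
3. *For every $u\in\mathbb R^U$ there is $f\in\mathcal V$ with*

$$\mathcal E(f)+\|u-\rho f\|_N^2\le\kappa_0E_N(u).\tag{4.1}$$

We first compare a vector with a function of the cells.

**Lemma 4.2.** *With probability at least $1-N^{-15}$, $\Omega_0$ holds, $U$ is nonempty, and there is a linear map $u\mapsto(\omega_\alpha)$ such that, for all $u\in\mathbb R^U$,*

$$\frac1N\sum_{i\in U}(u_i-\omega_{\alpha(i)})^2+v\sum_{\alpha\sim\beta}(\omega_\alpha-\omega_\beta)^2\lesssim E_N(u).\tag{4.2}$$

*Proof.* We use two elementary facts.

First, a connected graph with at least $\ell$ vertices and degrees at most $\Gamma$ can be split into connected *pieces* of sizes between $\ell$ and $2\Gamma\ell$. To see this, root a spanning tree and repeatedly cut off a minimal descendant subtree with at least $\ell$ vertices. Add the final remainder to the last piece.

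Second, if $S$ is connected and $i_0\in S$, then

$$\sum_{i\in S}(u_i-u_{i_0})^2\le|S|^2\sum_{\text{edges }ij\subset S}(u_i-u_j)^2.\tag{4.3}$$

Build $G_1\subset G$ from the same uniform variables, with $c_1=(1+c)/2$ in place of $c$. Let $U_1\subset U$ be the union of its components with at least $\ell$ vertices. Call a pair of vertices *near* if their cells are equal or adjacent. Given the points and $G_1$, the edges of $G$ are independent, and each near pair is an edge with probability at least $c_0/m$.

*(a) The set $U_1$ occupies every cell.* Apply Proposition 3.1 to $G_1$ and $Z_0^1$. Take $\mathcal W$ to be the line spanned by $f=v^{-1/2}\mathbf 1_{Q_\alpha}$, with $|f|=1$ and $\mathcal N=1/v$.

Here $Z_0^1(f,f)$ is $1/m$ times the number of vertices of $U_1$ in $Q_\alpha$. Its tree value is bounded below by a positive constant, since $c_1>1$. The error is $\tilde O(\delta+m^{-1/2})$. So, except with probability $N^{-19}$, every cell contains at least $c_0m$ vertices of $U_1$.

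Condition on points and a graph $G_1$ that have this property and satisfy $\Omega_0$. Split $U_1$ into pieces connected in $G_1$.

*(b) Vectors constant on pieces.* For $y\in\mathbb R^{U_1}$, let $\bar y_\alpha$ be its mean over the vertices of $U_1$ in $Q_\alpha$. Put

$$\mathcal D(y)=\frac1m\sum_{\text{near pairs }ij\subset U_1}(y_i-y_j)^2.$$

By (a),

$$\sum_{i\in U_1}(y_i-\bar y_{\alpha(i)})^2+m\sum_{\alpha\sim\beta}(\bar y_\alpha-\bar y_\beta)^2\le C\mathcal D(y).\tag{4.4}$$

Suppose $y$ is constant on each piece. The piece of $i$ has at least $\ell$ vertices, so it contains a vertex $i'$ with $(y_i-\bar y_{\alpha(i')})^2\le C\mathcal D(y)/\ell$. The cells of $i$ and $i'$ are joined by a simple path of at most $C\Gamma\ell h/r\le C\log^9N$ cells. Using (4.4) along this path, we find that every near pair satisfies

$$(y_i-y_j)^2\le C\Big(\frac1\ell+\frac{\log^9N}m\Big)\mathcal D(y)\le\frac C\ell\mathcal D(y).$$

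Thin the near edges of $G$ so that each has probability exactly $c_0/m$. Apply the matrix Chernoff inequality on the piecewise constant vectors modulo constants, with inner product $c_0\mathcal D$ and $\varrho=C/\ell$. Except with probability $Ne^{-\ell/C}$, all such $y$ satisfy

$$\mathcal D(y)\le C\sum_{\text{edges }ij\text{ of }G[U_1]}(y_i-y_j)^2.\tag{4.5}$$

*(c) Arbitrary vectors on $U_1$.* Work on $\Omega_0$. Given $u$, let $y$ be equal on each piece to the value of $u$ at a fixed vertex of that piece. Put $\omega_\alpha=\bar y_\alpha$.

By (4.3), $\sum_{U_1}(u_i-y_i)^2\lesssim NE_N(u)$. Since degrees are at most $\Gamma$, the right side of (4.5) is also $\lesssim NE_N(u)$. Now (4.4) proves (4.2) with the first sum restricted to $U_1$.

*(d) The remaining vertices.* Reveal the graph induced by $G$ on $U_1^c$, and assume its degrees are at most $\Gamma$. Split each of its components with at least $\ell$ vertices into pieces.

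By (a), the vertices of $U_1^c$ independently have an edge to $U_1$ with probability at least $c_0$. Except with probability $Ne^{-c_0\ell}$, every new piece is therefore adjacent to $U_1$. A smaller component of $G[U_1^c]$ that lies in $U$ is adjacent to $U_1$ by the definition of $U$.

Thus $U\setminus U_1$ is a disjoint union of connected sets $S$ of size at most $2\Gamma\ell$, each adjacent to some vertex $j_S\in U_1$. For $i\in S$ write

$$u_i-\omega_{\alpha(i)}=(u_i-u_{j_S})+(u_{j_S}-\omega_{\alpha(j_S)})+(\omega_{\alpha(j_S)}-\omega_{\alpha(i)}).$$

We sum the squares of each term over $i$.

- The first term is controlled by (4.3) on $S\cup\{j_S\}$. These sets have disjoint edge sets.
- The second is controlled by (c), since each vertex of $U_1$ serves at most $\Gamma$ sets.
- For the third, join the two cells by a path of length $\lesssim1$. Each pair of adjacent cells is used by $\lesssim m$ vertices $i$, so (c) applies again.

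Each sum is $\lesssim NE_N(u)$, which proves (4.2). ∎

*Proof of Proposition 4.1.* If $E_N(u)=0$, then (4.2) forces $\omega$, and hence $u$, to be constant. This gives statement 1.

The kernel of $u\mapsto\omega$ has codimension at most $A/v$, and on it $\|u\|_N^2\lesssim E_N(u)$. This gives statement 2.

For statement 3, let $\tilde f=\sum_\alpha\omega_\alpha\mathbf 1_{Q_\alpha}$ and let $f$ be its orthogonal projection on $\mathcal V$. Lemma 2.1 and (4.2) give $\mathcal E(\tilde f)\lesssim E_N(u)$. The spectral theorem gives $\mathcal E(f)\le\mathcal E(\tilde f)$ and $\|\tilde f-f\|^2\le2\mathcal E(\tilde f)$. For $x\in Q_\alpha$,

$$(f(x)-\omega_\alpha)^2\le2\big(\operatorname*{osc}_{Q_\alpha}f\big)^2+\frac Cv\int_{Q_\alpha}(f-\tilde f)^2d\pi.$$

Sum over the at most $Cm$ points in each cell and use Lemma 2.1. We get $N^{-1}\sum_i(f(x_i)-\omega_{\alpha(i)})^2\le C\mathcal E(\tilde f)$. Together with (4.2), this proves (4.1). ∎

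## 5 Heat-corrected Dirichlet form in Step 2

Fix $T=\lceil2\Gamma\kappa_0\log N\rceil$, so that $T\lesssim1$. The candidate eigenvectors are

$$Jf=P^T\rho f.$$

**Proposition 5.1 (Corrected forms).** *With probability at least $1-N^{-10}$, the conclusions of Proposition 4.1 hold, together with the following estimates. They hold for both weights, all $\Lambda\in(0,\frac12]$, all $g,g'\in\mathcal V_\Lambda$ and all $f\in\mathcal V$, with $\eta=\eta(\Lambda)$.*

*Energy and residual:*

$$|E_N(Jg,Jg')-\sigma\mathcal E(g,g')|\lesssim\eta|g|_{\mathcal E}|g'|_{\mathcal E},\qquad\|LJg\|_N^2\lesssim\eta\,\mathcal E(g),\tag{5.1}$$

$$|E_N(Jg,Jf)-\sigma\mathcal E(g,f)|\lesssim\sqrt\eta\,|g|_{\mathcal E}|f|_{\mathcal E}.\tag{5.2}$$

*Mass:*

$$(Jg,Jg')_w,\ \ (Jg,\rho g')_w,\ \ (\rho g,\rho g')_w\ =\ \theta_w\langle g,g'\rangle+\tilde O(\eta\|g\|\|g'\|),\tag{5.3}$$

$$|(Jg,\rho f)_w-\theta_w\langle g,f\rangle|\lesssim\|g\|\big(\sqrt\eta\,\|f\|+|f|_{\mathcal E}\big),\tag{5.4}$$

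$$\|\rho f\|_w\lesssim\|f\|,\qquad\|\rho f-Jf\|_w\lesssim|f|_{\mathcal E}.\tag{5.5}$$

*Uncorrected energy:*

$$E_N(\rho g)=(\theta_D+\tilde O(\eta))\,\mathcal E(g).\tag{5.6}$$

The constant $\sigma$ comes from the next lemma. Put $s_t=\mathbb E[\chi\xi_t]$ on the tree.

**Lemma 5.2 (Speed).** *For $T\le t\le2T+1$, we have $2\Gamma(s_{t+1}-s_t)=\sigma+\tilde O(\delta+1/m)$.*

*Proof.* We compute on the finite graph. Let $\Sigma_t=N^{-1}\sum_{o\in U}\mathsf E_o\xi_t$. Since $\xi_t\le t$, Lemma 3.2 gives $\mathbb E\Sigma_t=s_t+\tilde O(\delta+1/m)$.

Work on the event of Proposition 4.1. If $\xi_t>0$, exactly one move shortens the reduced path and all other moves lengthen it. If $\xi_t=0$, every move lengthens it. Since $P$ is doubly stochastic,

$$2\Gamma(\Sigma_{t+1}-\Sigma_t)=\frac1N\sum_{i\in U}(D_i-2)+\frac2N\sum_{o\in U}\mathsf E_o\mathbf 1_{\{\xi_t=0\}}.$$

The event $\xi_t=0$ implies $X_t=o$. By statement 2 of Proposition 4.1, the last term is at most

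$$\frac2N\operatorname{tr}P^t\le\frac{2A}m+2\Big(1-\frac1{2\Gamma\kappa_0}\Big)^T\le\frac Cm.$$

The first term on the right equals $Z_0^D(1,1)-2Z_0^1(1,1)$. By Lemma 3.2 and (2.3), the expectation of this expression is $\sigma+\tilde O(\delta+1/m)$.

All the quantities involved are always $O(\Gamma)$, so the exceptional event contributes $O(\Gamma N^{-15})$. Taking expectations proves the lemma. ∎

*Proof of Proposition 5.1.* Apply Proposition 3.1 to $Z_t^w$ on $(\mathcal V_\Lambda,\|\cdot\|)$, and to $F_t$ on the mean-zero part of $(\mathcal V_\Lambda,|\cdot|_{\mathcal E})$. Condition (3.2) holds with $\mathcal N=\mathcal N(\Lambda)$, by Lemma 2.1 and (A2). We use $t\in\{0,1,T,2T,2T+1,2T+2\}$. There are at most $N$ distinct spaces $\mathcal V_\Lambda$, so a union bound gives the stated probability.

For $0\le\nu\le\frac12$ and integers $n\ge0$,

$$0\le1-(1-\nu)^n\le n\nu,\qquad|1-(1-\nu)^n-n\nu|\le n^2\nu^2.$$

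Insert these bounds in (3.1), and write $\zeta(\Lambda)=\eta(\Lambda)-\Lambda$. For $g,g'\in\mathcal V_\Lambda$ we obtain

$$|F_t(g,g')-s_t\mathcal E(g,g')|\lesssim\zeta(\Lambda)|g|_{\mathcal E}|g'|_{\mathcal E}+\|(I-H)g\|\,\|(I-H)g'\|,\tag{5.7}$$

$$|Z_t^w(g,g')-\theta_w\langle g,g'\rangle|\lesssim\zeta(\Lambda)\|g\|\|g'\|+|g|_{\mathcal E}|g'|_{\mathcal E}.\tag{5.8}$$

On $\mathcal V_\Lambda$ we have $\|(I-H)g\|\le\sqrt\Lambda|g|_{\mathcal E}$ and $|g|_{\mathcal E}\le\sqrt\Lambda\|g\|$. Lemma 2.1 also gives $\zeta(\frac12)\le C(\delta+m^{-1/2})\le C\sqrt\eta$.

Because $L=2\Gamma(I-P)$,

$$E_N(Jg,Jf)=2\Gamma\,(F_{2T+1}-F_{2T})(g,f),$$

$$\|LJg\|_N^2=-4\Gamma^2\,(F_{2T+2}-2F_{2T+1}+F_{2T})(g,g).$$

Lemma 5.2 and (5.7) now give (5.1). In the second difference, the two copies of $\sigma$ cancel. Using (5.7) at level $\frac12$ gives (5.2) in the same way.

Estimate (5.8) at level $\frac12$ gives (5.4) and the first half of (5.5). For the second half, $(I-P^T)^2\le I-P^T$ implies

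$$\|\rho f-Jf\|_w^2\le\Gamma F_T(f,f)\lesssim\mathcal E(f).$$

The last two cases of (5.3) follow from (5.8). The first case follows from them, from (5.5), and from the identity

$$(Jg,Jg')_w=(Jg,\rho g')_w+(\rho g,Jg')_w-(\rho g,\rho g')_w+(Jg-\rho g,Jg'-\rho g')_w.$$

Finally, $E_N(\rho g)=2\Gamma F_1(g,g)$ and $2\Gamma s_1=\theta_D+O(1/N)$. So (5.7) gives (5.6). ∎

## 6 Step 3 and eigen-convergence

**Theorem 6.1 (Eigen-convergence on general spaces).** *Let Assumptions 1 and 2 hold, and let $c>1$. There are $b=b(d)$ and $N_0=N_0(A,d,c)$ with the following property. Put $\kappa=(\log N)^b$, and suppose $N\ge N_0$ and $\delta+1/m\le1/\kappa$. Then, with probability at least $1-N^{-10}$, the following hold.*

1. *The graph has exactly one component $U$ with at least $\log^2N$ vertices, and*

$$\Big|\frac{|U|}N-\theta\Big|+|\bar D-c(2-\theta)|\le\kappa\Big(\delta+\frac1m+\frac1{\sqrt N}\Big).$$

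2. *Let $\lambda_k$ be the $k$-th smallest eigenvalue of $L_{un}$ or of $L_{rw}$. For every $k\ge2$ with $\nu_k\le\kappa^{-2}$,*

$$\Big|\frac{\lambda_k}{\nu_k}-1\Big|\le\kappa\,\eta_k,\qquad\text{where }\ \eta_k=\eta(\kappa\nu_k)\le\kappa\nu_k+\delta+Cm^{-1/2}.$$

3. *For such $k$, let $u_k$ be a corresponding eigenvector with $\|u_k\|_w^2=\theta_w$. Let $\mathrm{gap}_k$ be the distance from $\nu_k$ to the rest of the spectrum of $I-H$. Then some $\varphi$ in the $\nu_k$-eigenspace satisfies*

$$\|u_k-\rho\varphi\|_w\le\kappa\Big(\sqrt{\eta_k}+\frac{\eta_k\nu_k}{\mathrm{gap}_k}\Big).$$

The proof is deterministic on the event of Proposition 5.1. Call $\Lambda$ *admissible* if $\eta(\Lambda)$ is so small, as a negative power of $\log N$, that the error in (5.3) is at most $\frac12\theta_w\|g\|\|g'\|$. In that case $J$ is injective on $\mathcal V_\Lambda$.

**Lemma 6.2 (The orthogonal complement).** *Let $\Lambda$ be admissible and put $\eta=\eta(\Lambda)$. If $z$ is orthogonal to $J\mathcal V_\Lambda$ in $(\cdot,\cdot)_w$, then for all $g\in\mathcal V_\Lambda$,*

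$$\Lambda\|z\|_w^2\lesssim E_N(z),\qquad|E_N(Jg,z)|\lesssim\sqrt\eta\,|g|_{\mathcal E}\,E_N(z)^{1/2}.$$

*Proof.* Put $e=E_N(z)^{1/2}$. By (4.1), $z=\rho f+z'$ with $f\in\mathcal V$ and $|f|_{\mathcal E}+\|z'\|_w\lesssim e$. Split $f=f_0+f_1$, with $f_0\in\mathcal V_\Lambda$ and $f_1\perp\mathcal V_\Lambda$. Then $|f_1|_{\mathcal E}\lesssim e$ and $\|f_1\|\lesssim e/\sqrt\Lambda$.

Orthogonality gives

$$0=(Jf_0,\rho f_0)_w+(Jf_0,\rho f_1)_w+(Jf_0,z')_w.$$

The first term is at least $\frac12\theta_w\|f_0\|^2$. By (5.3) and (5.4), the other two are $\tilde O\big(\|f_0\|(1+\sqrt{\eta/\Lambda})e\big)$. Since $\eta\ge\Lambda$,

$$\|f_0\|\lesssim\sqrt{\eta/\Lambda}\;e.$$

Hence $\|f\|\lesssim e/\sqrt\Lambda$, and (5.5) gives the first claim.

Again by (5.5), $z=Jf+z''$ with $\|z''\|_N\lesssim e$. By (5.1) and (5.2),

$$E_N(Jg,z)=E_N(Jg,Jf)+(LJg,z'')_N=\sigma\mathcal E(g,f_0)+\tilde O(\sqrt\eta\,|g|_{\mathcal E}\,e).$$

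Finally, $|\mathcal E(g,f_0)|\le|g|_{\mathcal E}\sqrt\Lambda\|f_0\|\lesssim\sqrt\eta\,|g|_{\mathcal E}\,e$. ∎

*Proof of Theorem 6.1.* Statement 1 follows from Proposition 4.1 and from (5.3) with $g=g'=1$ and $\Lambda\downarrow0$. Indeed $|U|/N=(1,1)_N$ and $\bar D=(1,1)_D/(1,1)_N$.

*Eigenvalues.* Let $\hat\lambda_k$ be the $k$-th eigenvalue of $E_N$ relative to $(\cdot,\cdot)_w$. It is the $k$-th eigenvalue of $D-W$ when $w=1$, and of $I-D^{-1}W$ when $w=D$.

For admissible $\Lambda$, write any vector uniquely as $u=Jg+z$, with $g\in\mathcal V_\Lambda$ and $z$ as in Lemma 6.2. That lemma, (5.1), (5.3) and Young's inequality give a number $1\le\kappa_1\lesssim1$, independent of $\Lambda$, such that

$$E_N(u)\ge\sigma(1-\kappa_1\eta)\mathcal E(g)+\tfrac12E_N(z),\qquad E_N(z)\ge\frac\Lambda{\kappa_1}\|z\|_w^2,$$

$$\|u\|_w^2\le\theta_w(1+\kappa_1\eta)\|g\|^2+\|z\|_w^2.$$

Choose $\Lambda=4\kappa_1(1+\sigma/\theta)\nu_k$. If $b$ is large enough, then $\Lambda\le\kappa\nu_k$ and $\eta=\eta(\Lambda)\le C\kappa^{-1/2}$. So $\Lambda$ is admissible, and $\kappa_1\eta$ is small.

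The vectors with $g\perp\varphi_1,\dots,\varphi_{k-1}$ form a subspace of codimension $k-1$. On it $\mathcal E(g)\ge\nu_k\|g\|^2$, and the inequalities above give

$$\frac{E_N(u)}{\|u\|_w^2}\ge\frac\sigma{\theta_w}\nu_k(1-2\kappa_1\eta).$$

On the $k$-dimensional space spanned by $J\varphi_1,\dots,J\varphi_k$, the same quotient is at most $\frac\sigma{\theta_w}\nu_k(1+\tilde O(\eta))$, by (5.1) and (5.3). The min-max principle yields

$$\hat\lambda_k=\frac\sigma{\theta_w}\nu_k(1+\tilde O(\eta)).\tag{6.1}$$

By statement 1, $\bar D-2=\frac\sigma{\theta_1}(1+\tilde O(\eta))$ and $1-2/\bar D=\frac\sigma{\theta_D}(1+\tilde O(\eta))$. Since $\eta\le\eta_k$, statement 2 follows.

*Eigenvectors.* Write $u_k=Jg+z$. Then $\|g\|\le2$ and $|g|_{\mathcal E}\le2\sqrt\Lambda$. Testing the eigenvalue equation against $z$ gives

$$E_N(z)-\hat\lambda_k\|z\|_w^2=-E_N(Jg,z).$$

By (6.1) and the choice of $\Lambda$, the left side is at least $\frac12E_N(z)$. Lemma 6.2 then gives $E_N(z)\lesssim\eta\Lambda$ and $\|z\|_w^2\lesssim\eta$.

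Next test against $Jg'$ for $g'\in\mathcal V_\Lambda$. By (5.1), (5.3), (6.1) and Lemma 6.2,

$$|\mathcal E(g,g')-\nu_k\langle g,g'\rangle|\lesssim\eta\Lambda\|g'\|.$$

Thus $\|(I-H-\nu_k)g\|\lesssim\eta\nu_k$. The projection $\varphi$ of $g$ on the $\nu_k$-eigenspace therefore satisfies $\|g-\varphi\|\lesssim\eta\nu_k/\mathrm{gap}_k$. Statement 3 follows from (5.5) and the decomposition

$$u_k-\rho\varphi=z+(Jg-\rho g)+\rho(g-\varphi).\qquad∎$$

## 7 Gaussian kernel on manifolds and density correction

### 7.1 Eigen-convergence rate

Let $\mathcal M$ be a closed connected smooth $d$-dimensional submanifold of a Euclidean space, and let $p$ be a smooth positive probability density on it. Put $\Delta_pf=p^{-1}\operatorname{div}(p\nabla f)$, and let $0=\mu_1<\mu_2\le\cdots$ be the eigenvalues of $-\Delta_p$. For uniform $p$, $\Delta_p$ is the Laplace–Beltrami operator.

We allow errors in the density. Draw the points i.i.d. with density $p_1$, and join $i$ and $j$ with probability

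$$\frac cN\,\frac{K_\epsilon(x_i,x_j)}{\sqrt{p_2(x_i)p_2(x_j)}}.$$

Here $p_1,p_2$ are deterministic Borel functions with $|p_1/p-1|\le\delta_0$ and $|p_2/p-1|\le\delta_0$. The model of the introduction has $p_1=p_2=p=1/\mathrm{Vol}(\mathcal M)$ and $\delta_0=0$. In this section constants may also depend on $(\mathcal M,p)$.

**Theorem 7.1 (Eigen-convergence at any average degree above one).** *Let $c>1$. There is $b=b(d)$ with the following property. Put $\kappa=(\log N)^b$, and suppose that $N$ is large and $\epsilon+(N\epsilon^{d/2})^{-1}+\delta_0\le1/\kappa$. Then, with probability at least $1-N^{-10}$, the eigenvalues of both matrices in (1.1) satisfy*

$$\Big|\frac{\lambda_k}{\epsilon\mu_k}-1\Big|\le\kappa\,\mathrm{Err}_k,\qquad\mathrm{Err}_k=\epsilon\mu_k+\frac1{N\epsilon^{d/2}}+\sqrt{\frac kN}+\delta_0,$$

*simultaneously for all $k\ge2$ with $\epsilon\mu_k\le1/\kappa$.*

*For each fixed $k\ge2$ and large $N$, on the same event, every corresponding eigenvector with $\|u_k\|_w^2=\theta_w$ satisfies*

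$$\kappa^{-1}\sqrt\epsilon\le\min_\psi\|u_k-\rho\psi\|_w\le\kappa\sqrt{\mathrm{Err}_k},$$

*where $\psi$ ranges over the $\mu_k$-eigenspace of $-\Delta_p$.*

*Proof.* Take the geodesic distance, $\pi=p\,dV$, $r=\sqrt\epsilon$ and $v=\epsilon^{d/2}$. Assumption 1 holds. Let $K=K_\epsilon/\sqrt{p_2(x)p_2(y)}$, and let $H$ be the kernel of $e^{\epsilon\Delta_p}$ with respect to $\pi$.

*The kernels.* The Riemannian heat kernel $\mathcal H_t$ has the following properties for small $t$ [9, Theorem 2.1 and Lemma 2.2].

- Everywhere, $\mathcal H_t\le Ct^{-d/2}e^{-\mathrm{dist}^2/5t}$.
- If $\|x-y\|^2\le6(10+d/2)\,t\log(1/t)$, then $\mathcal H_t=K_t(1+O(t\log^2t))+O(t^3)$.
- Outside that range, $\mathcal H_t=O(t^{10})$.

Multiplication by $\sqrt p$ conjugates $\Delta_p$ to $\Delta-\Delta\sqrt p/\sqrt p$, and this potential is bounded. The comparison principle gives

$$H(x,y)=e^{O(\epsilon)}\frac{\mathcal H_\epsilon(x,y)}{\sqrt{p(x)p(y)}}.$$

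Euclidean and geodesic distances on $\mathcal M$ are comparable. Hence Assumption 2 holds with $\delta=C(\delta_0+\epsilon\log^2\epsilon)\lesssim\delta_0+\epsilon$. Moreover $\nu_k=1-e^{-\epsilon\mu_k}$.

*The function $\mathcal N$.* A function $f\in\mathcal V_\Lambda$ is a combination of eigenfunctions with $\mu_j\le\bar\mu:=1+2\Lambda/\epsilon$. Elliptic regularity gives

$$\|f\|_{H^d}\le C\bar\mu^{d/2}\|f\|,\qquad\|\nabla f\|_{H^d}\le C\bar\mu^{d/2}\|\nabla f\|,$$

where $H^d$ is the Sobolev space. Apply the interpolation inequality $\|\phi\|_\infty^2\le C\|\phi\|\,\|\phi\|_{H^d}$ to $f$ and to $\nabla f$. Since $\epsilon\|\nabla f\|^2\le2\mathcal E(f)$ on $\mathcal V$, we obtain

$$\mathcal N(\Lambda)\le C(1+\Lambda/\epsilon)^{d/2}.$$

*Upper bounds.* Weyl's law gives $\mu_k\asymp k^{2/d}$ for $k\ge2$. The quantity $\eta_k$ of Theorem 6.1 is therefore $\lesssim\mathrm{Err}_k$. Also $\nu_k=\epsilon\mu_k(1+O(\epsilon\mu_k))$, and for fixed $k$ the ratio $\nu_k/\mathrm{gap}_k$ is bounded. Theorem 6.1 gives both upper bounds, after $b$ is increased.

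*Lower bound.* We may assume $\|u_k-\rho\psi\|_w\le\sqrt\epsilon$. Then $\|\psi\|=1+o(1)$ by (5.3). By (5.6) and (6.1),

$$E_N(\rho\psi)=(\theta_D+o(1))\nu_k,\qquad E_N(u_k)=(\sigma+o(1))\nu_k.$$

Since $\sigma<\theta_D$, the triangle inequality for $E_N^{1/2}$ gives $E_N(u_k-\rho\psi)\ge c_0\nu_k$. The bound $E_N(u)\le2\Gamma\|u\|_w^2$ finishes the proof. ∎

**Remark 2 (Choice of $\epsilon$).** Fix $k$, and let $d\ge2$ and $\delta_0=0$. For $\epsilon\ge N^{-2/(d+2)}$ we have $\mathrm{Err}_k=O(\epsilon)$. The choice $\epsilon=N^{-2/(d+2)}$ gives the eigenvalue rate $N^{-2/(d+2)}$. Throughout this range of $\epsilon$, the two eigenvector bounds agree up to logarithms. For $d=1$, the choice $\epsilon=N^{-2/3}$ gives the eigenvalue rate $N^{-1/2}$.

### 7.2 Density-corrected graph Laplacian

For non-uniform $p$, thinning the sample recovers the Laplace–Beltrami operator.

**Corollary 7.2.** *Let the points be i.i.d. with density $p$. Let $\hat p$ and $\tau$ be chosen independently of them, with $|\hat p/p-1|\le\delta_0$ and $\frac14\min p\le\tau\le\min\hat p$. Keep $x_i$ with probability $\tau/\hat p(x_i)$, and join two kept points with probability $cK_\epsilon(x_i,x_j)/(\tau N)$. Then the eigenvalue bound of Theorem 7.1 holds with probability $1-O(N^{-10})$, with $\mu_k$ the Laplace–Beltrami eigenvalues and a possibly larger $b$.*

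*Proof.* Given their number $N'$, the kept points are i.i.d. with density proportional to $p/\hat p$. This density is $(1+O(\delta_0))/\mathrm{Vol}(\mathcal M)$. By Bernstein's inequality, with probability at least $1-N^{-10}$,

$$N'=\tau N\,\mathrm{Vol}(\mathcal M)\big(1+O(\delta_0+\sqrt{\log N/N})\big).$$

Apply Theorem 7.1 to these $N'$ points, with the uniform reference density and the constant function $p_2=\tau N/N'$. ∎

## 8 Discussion

The factor $\bar D-2$ has a topological meaning. If the giant component has $n_V$ vertices and $n_E$ edges, then $1-2/\bar D=(n_E-n_V)/n_E$. Up to a negligible term, this is the number of independent cycles per edge. As $c\downarrow1$, the conductivity $\sigma$ is asymptotic to $\frac43(c-1)^3$. Our theorems keep $c$ fixed, and we do not determine how fast it may approach $1$ with $N$.

The results have several other limitations. The powers of $\log N$ are large and have not been optimized. We prove no matching lower bound for the eigenvalue error. The eigenvector error is at least $\sqrt\epsilon$ up to logarithms, whereas the full kernel has eigenvector bias $O(\epsilon)$ [9]. So sparsity has a real cost for eigenvectors, and they are defined only on the fraction $\theta$ of the sample that lies in the giant component.

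Finally, we need $m$ to be at least a power of $\log N$. For bounded $m$, short cycles persist and the tree calculation no longer identifies the diffusivity. That is the regime of [2].

## Appendix A. Proof of Lemma 2.1

We have $\mathcal E(f)=\frac12\iint H(x,y)(f(x)-f(y))^2\pi(dx)\pi(dy)$. Points in equal or adjacent cells are at distance at most $5r$. The lower bound in (B1) and Jensen's inequality therefore give $\sum_\alpha e_\alpha(f)\le C\mathcal E(f)$.

Put $s_{\alpha\beta}=1+\mathrm{dist}(z_\alpha,z_\beta)/r$. Chaining along a simple path of cells gives

$$\int_{Q_\beta}(f-\bar f_\alpha)^2d\pi\le Cs_{\alpha\beta}\sum_{\gamma:\,s_{\alpha\gamma}\le Cs_{\alpha\beta}}e_\gamma(f).$$

On $Q_\alpha\times Q_\beta$ we have $H\le Cv^{-1}e^{-s_{\alpha\beta}/A}$. Sum over $\beta$, using the polynomial growth of the number of cells. For every $x\in Q_\alpha$ this gives

$$\int H(x,y)(f(y)-\bar f_\alpha)^2\pi(dy)\le e_\alpha^*(f):=\frac Cv\sum_\gamma e^{-s_{\alpha\gamma}/C}e_\gamma(f),\tag{A.1}$$

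and $v\sum_\alpha e_\alpha^*(f)\le C\sum_\gamma e_\gamma(f)$. Integrating (A.1) in $x$ proves $\mathcal E(f)\le C\sum_\alpha e_\alpha(f)$. The graph of cells is connected, so $\mathcal E(f)=0$ only for constant $f$. Thus $\nu_2>0$.

Now let $f\in\mathcal V$. Write $f=Hf'$, where $f'\in\mathcal V$, $\|f'\|\le2\|f\|$ and $\mathcal E(f')\le4\mathcal E(f)$. For $x\in Q_\alpha$, Jensen's inequality gives

$$f(x)^2\le\frac Cv\sum_\beta e^{-s_{\alpha\beta}/A}\int_{Q_\beta}f'^2d\pi,\qquad(f(x)-\bar f'_\alpha)^2\le e_\alpha^*(f').$$

Summing the first inequality over the cells gives $v\sum_\alpha\sup_{Q_\alpha}f^2\le C\|f\|^2$. Each cell meets at most $Cs^d$ of the balls $B(z_\alpha,sr)$, which proves the bound on suprema.

For $\alpha\sim\beta$, the second inequality gives

$$\Big(\operatorname*{osc}_{Q_\alpha\cup Q_\beta}f\Big)^2\le C\big(e_\alpha^*(f')+e_\beta^*(f')+e_\alpha(f')/v\big).$$

Chain along at most $Cs$ cells and apply the Cauchy–Schwarz inequality. When we sum over the balls, each cell is counted at most $Cs^d$ times. This proves the bound on oscillations. Taking $s=2$ in the two bounds gives $\mathcal N(\Lambda)\le C/v$. ∎
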